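\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\E{\mathbb{E}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\LC{\Lambda_{\textnormal{Cram\'er},w}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Gowers uniformity of growing order]{Gowers uniformity of growing order for the M\"obius and von Mangoldt functions, and the exact error in the Cram\'er model}
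\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $N^{-1/2^k}\ll\|\mu\|_{U^k[N]}\ll N^{-1/C^k}$ for all $k\geq 2$, where $C$ and the implied constants are absolute. Thus the M\"obius function is Gowers uniform of every order up to $c\log\log N$, a range that is best possible apart from the value of $c$. We prove corresponding upper bounds for the von Mangoldt function $\Lambda$. For fixed $k$ we also obtain an asymptotic formula for the $U^k[N]$ distance from $\Lambda$ to its Cram\'er model of level $w$, and we determine the range of $\log w$ in which it holds, including the constant. The proofs use the zero-free half-plane for Dirichlet $L$-functions, but no inverse theorem for the Gowers norms.
\end{abstract}

\maketitle

\section{Introduction}

In what follows $k\geq2$ is an integer and $N\geq 3$ is a real number. The order $k$ is \emph{not} regarded as fixed: the constants $C,c>0$ and all implied constants are absolute unless a subscript says otherwise.

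Our subject is the size of the Gowers norms \cite{gowers} of the M\"obius function $\mu$ and the von Mangoldt function $\Lambda$ on $[N]\coloneqq\{1,\dots,\lfloor N\rfloor\}$. We normalize these norms as in \cite{tt}.

\begin{definition}[Gowers norms]
Write $\cC$ for complex conjugation. For a finitely supported $f\colon\Z\to\C$ and $j\geq1$, put
$$\|f\|_{\tilde U^j}^{2^j}\coloneqq\sum_{n\in\Z,\ h\in\Z^j}\ \prod_{\omega\in\{0,1\}^j}\cC^{|\omega|}f(n+\omega\cdot h).$$
For any $f$ defined on $[N]$, put $\|f\|_{U^k[N]}\coloneqq\|f1_{[N]}\|_{\tilde U^k}/\|1_{[N]}\|_{\tilde U^k}$.
\end{definition}

One expects $\mu$ to be small in these norms, and $\Lambda$ to be close to a model that records its bias to small moduli. We use the Cram\'er model and the model of Heath-Brown \cite{hb},
$$\LC(n)\coloneqq\frac{P(w)}{\phi(P(w))}1_{(n,P(w))=1},\qquad \Lambda^\sharp(n)\coloneqq\sum_{d\leq N^{1/2}}\frac{\mu(d)}{\phi(d)}c_d(n),$$
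where $P(w)\coloneqq\prod_{p<w}p$ and $c_d$ is the Ramanujan sum. The earlier results are the following.

\begin{theorem}[Earlier bounds]\label{known}
Fix $k$, and let $2\leq w\leq\exp(\log^{1/10}N)$.
\begin{itemize}
\item[(i)] (Green, Tao and Ziegler \cite{gt-linear,gt-mobius,gtz}) The norms $\|\mu\|_{U^k[N]}$ and $\|\Lambda-\LC\|_{U^k[N]}$ tend to zero as $N,w\to\infty$.
\item[(ii)] (Tao and Ter\"av\"ainen \cite[Theorem 1.4]{tt}) They are $O_k((\log\log N)^{-c_k})$ and $O_k((\log\log N)^{-c_k}+w^{-c_k})$ respectively.
\item[(iii)] (Leng \cite{leng}, using \cite{lss}; see \cite{mtw} and \cite[Theorem 1.1]{ter} for the dependence on $w$) They are $O_k(\exp(-\log^{c_k}N))$ and $O_k(\exp(-\log^{c_k}N)+w^{-1/2^{k+2}})$ respectively.
\end{itemize}
\end{theorem}

The papers cited in (iii) subtract a correction for a possible Siegel zero. That correction is no longer needed, by the following recent theorem of OpenAI \cite[Theorem 1.1]{qrh}; see also \cite{liu}.

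\begin{theorem}[Zero-free half-plane]\label{qrh}
No Dirichlet $L$-function has a zero with $\operatorname{Re}s>7/8$.
\end{theorem}

Our upper bounds for $\mu$ and $\Lambda$ depend on Theorem \ref{qrh}, which is at present available as a preprint. Our first main result saves a power of $N$ and gives the dependence of the exponent on $k$ in its correct form.

\begin{theorem}[Uniformity of growing order]\label{main}
There is an absolute constant $C$ such that, for all $k\geq2$ and $N\geq3$,
\begin{equation}\label{main-mu}
N^{-1/2^k}\ll\|\mu\|_{U^k[N]}\ll N^{-1/C^k}
\end{equation}
and
\begin{equation}\label{main-cr}
\|\Lambda-\LC\|_{U^k[N]}\ll w^{-1/C^k}\log^2N\qquad\text{for }2\leq w\leq\exp(\log^{1/2}N),
\end{equation}
with absolute implied constants. Moreover,
\begin{equation}\label{main-hb}
\|\Lambda-\Lambda^\sharp\|_{U^k[N]}\ll_kN^{-1/C^k}.
\end{equation}
\end{theorem}

The lower bound in \eqref{main-mu} is elementary, and shows that the upper bound is optimal except for the value of $C$. In particular, $\|\mu\|_{U^k[N]}\to0$ uniformly for $k\leq c\log\log N$, whereas $\|\mu\|_{U^k[N]}\gg1$ as soon as $2^k\geq\log N$.

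\subsection{The exact error in the Cram\'er model}

For fixed $k$, the upper bounds for $\Lambda-\LC$ in Theorem \ref{known} can be replaced by an asymptotic formula. Define the singular series
$$\mathfrak S_k\coloneqq\prod_p\beta_p,\qquad\beta_p\coloneqq\E_{(x,h)\in(\Z/p\Z)^{k+1}}\prod_{\omega\in\{0,1\}^k}\frac p{p-1}1_{x+\omega\cdot h\neq0},$$
which converges to a positive number. We always write $u\coloneqq\log N/\log w$.

\begin{theorem}[Distance to the Cram\'er model]\label{sharp}
Fix $k\geq2$ and $0<\eps<1/2$.
\begin{itemize}
\item[(i)] If $N\geq100$ and $2\leq w\leq N^{1/\log\log N}$, then
$$\|\Lambda-\LC\|_{U^k[N]}=\Big(1+O_{k,\eps}\Big(\frac1w\Big)\Big)\Big(\mathfrak S_k\sum_{p\geq w}\frac1{p^{k+1}}\Big)^{1/2^k}+O_{k,\eps}\big(u^{-(1-\eps)u}\big).$$
\item[(ii)] If $w$ is sufficiently large and $(\log\log w)^2\leq v\leq\log w$, then there is an $N$ with $|u-v|\leq\eps v$ and $\|\Lambda-\LC\|_{U^k[N]}\geq u^{-(1+\eps)u}$.
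\end{itemize}
\end{theorem}

The exponent in the last error term of (i) does not deteriorate with $k$, and by (ii) it cannot be improved.

\begin{corollary}[The full range of the asymptotic formula]\label{range}
Fix $k\geq2$ and $0<\eps<1/2$, and put $L\coloneqq(2^{k-1}k^{-1}\log N\log\log N)^{1/2}$. Then
$$\|\Lambda-\LC\|_{U^k[N]}^{2^k}\sim\frac{\mathfrak S_k}{k\,w^k\log w}$$
as $w\to\infty$, uniformly in the range $\log w\leq(1-\eps)L$. The formula does not hold uniformly in the range $\log w\leq(1+\eps)L$.
\end{corollary}

\begin{remark}
It is natural to conjecture that $\|\mu\|_{U^k[N]}=N^{-1/2^k+o(1)}$ for fixed $k$. For $k=2$ this would already exclude zeros of $\zeta(s)$ in $\operatorname{Re}s>3/4$. We do not prove this conjecture, nor the weaker bound $O_k(N^{-c/2^k})$. Our constant $C$ is computable but large.
\end{remark}

\section{Discussion and set-up of the proof}

The proofs of Theorem \ref{known} pass through nilsequences, and the known inverse theorems lose too much for Theorem \ref{main}. We work instead with the functions that the Cauchy--Schwarz inequality produces directly. They are averages of the cylinder intersections of Babai, Nisan and Szegedy \cite{bns}.

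\begin{definition}[Dual functions and discrepancy]\label{dual-def}
A function $D\colon\Z^m\to\C$ is \emph{dual} if the function $(x_1,\dots,x_k)\mapsto D(x_1+\dots+x_k)$ on $(\Z^m)^k$ is an average, over some probability space, of products $b_1\cdots b_k$ in which $|b_i|\leq1$ and $b_i$ does not depend on $x_i$. We say that $D$ has \emph{size at most $M$} if $D/M$ is dual. For $X\geq1$ we put
$$\disc_X(f)\coloneqq\sup_{D\text{ dual}}\Big|\frac1X\sum_{n\leq X}f(n)D(n)\Big|.$$
\end{definition}

From now on $K$ stands for $C^k$, with $C$ a sufficiently large absolute constant. Both main theorems rest on the following estimate.

\begin{theorem}[Orthogonality to dual functions]\label{ortho}
We have $\disc_N(\mu)\leq KN^{-1/K}$ and $\disc_N(\Lambda-\Lambda^\sharp)\leq KN^{-1/K}$.
\end{theorem}

In Section \ref{sec:ortho} we deduce this from Vaughan's identity and the next three statements. Only the third uses Theorem \ref{qrh}.

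\begin{proposition}[Type I estimate]\label{type1}
Let $R\geq1$, $X\geq3$ and $|\gamma_d|\leq\tau(d)$. Then
$$\disc_X\Big(\sum_{R<d\leq X/R}\frac{\gamma_d}dc_d\Big)\leq KR^{-1/K}\log^{O(1)}X.$$
\end{proposition}

\begin{proposition}[Type II inverse theorem]\label{type2}
Let $0<\delta\leq1/2$, and let $A,B\geq\delta^{-K}$ be integers. Let $|\alpha|\leq1$, let $D$ be dual, and put
\begin{equation}\label{F-def}
F(b)\coloneqq\E_{a\in[A]}\alpha(a)D(ab)\qquad(b\in\Z).
\end{equation}
If $\E_{b\in[B]}|F(b)|^2\geq\delta$, then $|\sum_{b\in P}F(b)|\geq\delta^KB$ for some arithmetic progression $P\subset[-2kB,2kB]$.
\end{proposition}

\begin{lemma}[Major arcs]\label{major}
For $X\geq1$ and every arithmetic progression $P\subset[X]$ we have $\sum_{n\in P}\mu(n)\ll X^{9/10}$. Also $\sum_{n\leq X}\Lambda(n)=X+O(X^{9/10})$.
\end{lemma}

\begin{proof}
By Theorem \ref{qrh} and Littlewood's argument \cite[\S14.2]{titchmarsh}, we have $1/L(s,\chi)\ll_\eps(q(2+|s|))^\eps$ for $\operatorname{Re}s\geq8/9$ and every character $\chi$ modulo $q$. Perron's formula gives $\sum_{n\leq X}\mu(n)\chi(n)\ll_\eps q^\eps X^{8/9+\eps}$. We may suppose that $P$ lies in a class $a\bmod q$ with $q\leq X$. Write $n=gm$ with $g=(a,q)$, use $\mu(gm)=\mu(g)\mu(m)1_{(m,g)=1}$, and expand in characters. The second claim follows from the explicit formula.
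\end{proof}

The proof of Proposition \ref{type2} has three steps. First, the mean of a dual function hardly changes when it is restricted to the multiples of a typical small prime $t$ (Corollary \ref{dilate}). This lets us write a product of shifts of $F$ as $E(tz,t)$, for one dual function $E$ on $\Z^2$ and many $t$.

Second, a function of this form can correlate with $e(\theta z)$ only when $\theta$ lies on a major arc (Lemma \ref{minor}). The reason is that $1/t$ is not a polynomial in $t$. A qualitative form of this idea occurs in the work of Jenvey \cite{jenvey} and of Frantzikinakis and Host \cite{fh} on strongly stationary systems.

Third, we lower the degree, in the manner of Peluse \cite{peluse} and Peluse and Prendiville \cite{pp}. At each of the $k-1$ stages, many derivatives of $F$ have a Fourier coefficient of size $\eta$ near a fraction with denominator at most $\eta^{-K}$. Fixing this fraction by the pigeonhole principle would replace $\eta$ by $\eta^K$ at each stage, and would give the exponent $C^{-k^2}$. Lemma \ref{common} finds a common denominator at the cost of replacing $\eta$ by $\eta^{24}$, whatever the number of variables. It combines Gowers' additive quadruples \cite{gowers} with a decision tree on prime powers. Related energy estimates appear in \cite{chang,pz,hrsz,bm}.

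Type I and II sums have also been treated without the inverse theorem by Menon \cite{menon}, in a setting where the cancellation comes from a digital function.

\section{Notation}

We write $e(\theta)=e^{2\pi i\theta}$, $\|\theta\|$ for the distance to the nearest integer, $\tau$ for the divisor function, $*$ for Dirichlet convolution, and $\E$ for an average over a finite set. The symbol $\E_{t\sim T}$ denotes the average over the \emph{primes} $t\in(T,2T]$.

A statement involving $K$ asserts that it holds with $K=C^k$ for a suitable absolute constant $C$. Within a proof $C$ may increase from one occurrence to the next, and we use subscripts to freeze a value. Thus $2^kK$, $K^2$ and $K\log K$ may all be replaced by $K$. We use freely that $\log x\leq Kx^{1/K}$, and that $K^K\leq\delta^{-K^2}$ for $\delta\leq1/2$.

The Ramanujan sums $c_d(n)=\sum_{a\in(\Z/d\Z)^\times}e(an/d)$ are multiplicative in $d$ and satisfy
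\begin{equation}\label{ram}
c_d(n)=\sum_{a|(d,n)}a\mu(d/a),\qquad\sum_{d|a}c_d(n)=a1_{a|n},\qquad\frac1X\sum_{n\leq X}|c_d(n)|\leq\tau(d).
\end{equation}
Hence, for finitely supported $\lambda$,
\begin{equation}\label{hat}
\lambda*1=\sum_d\hat\lambda(d)c_d,\qquad\text{where}\quad\hat\lambda(d)\coloneqq\sum_{a:\,d|a}\frac{\lambda(a)}a.
\end{equation}
The first formula in \eqref{ram} also gives
\begin{equation}\label{pointwise}
\sum_{d\leq N}\frac{\tau(d)}d|c_d(n)|\ll\tau(n)^2\log^2N\qquad(n\geq1).
\end{equation}

\section{Some lemmas on dual functions}

\begin{lemma}[Basic properties]\label{basic}\
\begin{itemize}
\item[(i)] Dual functions are $1$-bounded. They are closed under products, conjugation, averages, multiplication by constants of modulus at most $1$, and composition with affine maps $\Z^{m'}\to\Z^m$.
\item[(ii)] The functions $e(\theta n)$ and $c_d(n)/d$, and indicators of residue classes, are dual.
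\item[(iii)] A function on $\Z$ of total variation $V$, supported on an interval of length $X\geq2$, has size $O(V\log X)$.
\item[(iv)] If $D$ is dual, $f\colon\Z\to\C$, $n\in\Z$ and $Z\geq1$, then
$$\Big|\E_{x\in[Z]^k}(fD)\Big(n+\sum_ix_i\Big)\Big|^{2^k}\leq\E_{x^0,x^1\in[Z]^k}\prod_{\omega\in\{0,1\}^k}\cC^{|\omega|}f\Big(n+\sum_ix_i^{\omega_i}\Big).$$
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is immediate from the definition. Characters are dual because $k\geq2$, and this gives (ii). In (iii) the Fourier transform is $O(V\min(X,\|\theta\|^{-1}))$, so it has $L^1$ norm $O(V\log X)$. Part (iv) follows from $k$ applications of the Cauchy--Schwarz inequality, the $i$th of which removes $b_i$; see \cite[Appendix B]{gt-linear}.
\end{proof}

\begin{lemma}[Comparison with the Gowers norm]\label{compare}
If $|f|\leq M$ on $[N]$, then
\begin{equation}\label{upper}
\|f\|_{U^k[N]}\ll M\big(\disc_N(f)/M\big)^{1/2^k}.
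\end{equation}
Moreover,
\begin{equation}\label{lower}
\|f\|_{U^k[N]}\gg|\E_{n\in[N]}f(n)|+N^{-1/2^k}\big(\E_{n\in[N]}|f(n)|^2\big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We may take $M=1$, $N$ an integer, and $f$ supported on $[N]$. Regard $[N]$ as a subset of $G=\Z/2N\Z$; this preserves the cubes with all vertices in $[N]$. There are at most $N^{k+1}$ such cubes. Taking $n\leq\lceil N/2\rceil$ and $0\leq h_i\leq N/2k$ shows that there are at least $(N/2k)^{k+1}$.

The periodic function $D(n)=\E_{h\in G^k}\prod_{\omega\neq0}\cC^{|\omega|}f(n+\omega\cdot h)$ is dual. Indeed, if $n=\sum x_i$ and we substitute $h_i=y_i-x_i$, then the factor indexed by $\omega$ is independent of $x_i$ whenever $\omega_i=1$. Since $\sum_{n\leq N}f(n)D(n)=(2N)^{-k}\|f\|_{\tilde U^k}^{2^k}$, we get $\|f\|_{U^k[N]}^{2^k}\leq(4k)^{k+1}\disc_N(f)$. This is \eqref{upper}.

By monotonicity of the Gowers norms on $G$, any $g$ supported on $[N]$ satisfies $\|g\|_{\tilde U^j}^{2^j}\geq(2N)^{j+1}|\E_Gg|^{2^j}$. Apply this with $(g,j)=(f,k)$ and with $(g,j)=(|f|^2,k-1)$. In the second case use
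$$\|f\|_{\tilde U^k}^{2^k}=\sum_h\|f\,\overline{f(\cdot+h)}\|_{\tilde U^{k-1}}^{2^{k-1}}\geq\||f|^2\|_{\tilde U^{k-1}}^{2^{k-1}}.$$
This gives \eqref{lower}.
\end{proof}

\section{Type I sums}

\subsection{Small moduli}

For small moduli one can estimate the Gowers norm directly. The small primes must be removed first, since they would contribute a constant that grows too quickly with $k$.

\begin{lemma}[Small moduli]\label{small}
Let $R\geq1$, $A\geq2$, $X\geq A^{2^{k+3}}$ and $|\gamma_d|\leq1$. Then $f=\sum_{R<d\leq A}\gamma_dc_d/d$ satisfies $\disc_X(f)\leq KR^{-1/K}\log A$.
\end{lemma}

\begin{proof}
We may assume $R<A$. Put $y=2^{2^{k+2}}$. Suppose first that $\gamma_d$ is supported on integers with no prime factor $p\leq y$. We claim that then
\begin{equation}\label{rough}
\disc_X(f)\ll kR^{-1/2^{k+2}}.
\end{equation}
Let $D$ be dual and $Z=\lceil X^{1/2}\rceil$. Shifting $n$ by $x_1+\dots+x_k$ with $x_i\in[Z]$ changes $X^{-1}\sum_{n\leq X}f(n)D(n)$ by $O(kAZ/X)$, which is acceptable. It therefore suffices to bound the right-hand side of Lemma \ref{basic}(iv) by $O(kR^{-1/4})$.

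Expand this average as a sum over at most $A^{2^k}$ tuples $\mathbf d=(d_\omega)$. Each term is $1$-bounded and periodic in each variable, with period at most $A^{2^k}$. Completing the averages thus costs $O(kA^{2^{k+1}}/Z)=O(kX^{-1/4})$ in total. What remains is at most $\sum_{\mathbf d}|\Gamma(\mathbf d)|$, where $\Gamma(\mathbf d)$ is the mean over $(x,h)$ of $\prod_\omega c_{d_\omega}(x+\omega\cdot h)/d_\omega$.

The function $\Gamma$ factors over primes. Let $d_\omega=p^{l_\omega}$ with $l=\max l_\omega\geq1$. If the maximum is attained only once, then averaging $x$ over a coset of $p^{l-1}\Z$ shows that $\Gamma=0$. Otherwise $|\Gamma|\leq4p^{-2l}$, since any two vertices are independent and uniform modulo $p^l$, and $|c_{p^l}|$ has mean at most $2$. For $p>y$ there are at most $(l+1)^{2^k}\leq p^{l/4}$ tuples with maximum $l$. Inserting the weight $(d_0/R)^{1/4}$, we obtain
$$\sum_{\mathbf d}|\Gamma(\mathbf d)|\leq R^{-1/4}\prod_{p>y}\Big(1+4\sum_{l\geq1}p^{-3l/2}\Big)\ll R^{-1/4}.$$
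This proves \eqref{rough}.

In general write $d=d'd''$, where $d'$ is the $y$-smooth part of $d$, and put $Y=R^{1/2^{k+4}}$. The function $c_{d'}/d'$ is dual. So by \eqref{rough} the terms with $d'\leq Y$ have discrepancy $O(kY(R/Y)^{-1/2^{k+2}})=O(k/Y)$. By the large sieve and Rankin's trick, the sum of the other terms has mean square on $[X]$
$$\ll\sum_{d\leq A,\ d'>Y}\frac1d\ll(\log A)\,Y^{-1/\log y}\prod_{p\leq y}\big(1-p^{1/\log y-1}\big)^{-1}\ll Y^{-1/\log y}\log y\log A.$$
Since $\log y\ll2^k$, the lemma follows.
\end{proof}

\begin{corollary}[Dilation by a prime]\label{dilate}
If $T\geq2$, $X\geq T^{2^{k+4}}$ and $D$ is dual, then
$$\E_{t\sim T}\Big|\frac tX\sum_{s\leq X/t}D(ts)-\frac1X\sum_{n\leq X}D(n)\Big|\leq KT^{-1/K}.$$
\end{corollary}

\begin{proof}
The difference equals $X^{-1}\sum_{n\leq X}D(n)c_t(n)$. Apply Lemma \ref{small} with $R=T$, $A=2T$, and $\gamma_t$ equal to $t/2T$ times a suitable phase. There are $\gg T/\log T$ primes $t$, and the logarithms can be absorbed.
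\end{proof}

\subsection{Large moduli}

The error term in a Type I sum is itself a multiple of a dual function of the modulus. We can therefore use Corollary \ref{dilate} to reduce the size of the modulus.

\begin{proof}[Proof of Proposition \ref{type1}]
We may assume $X\geq R^2$. Choose $K_1=C_1^k$ so that, for every $R_0\geq2$, the bound in Corollary \ref{dilate} with $T=R_0^{K_1}$ is at most $R_0^{-5}$. Define $R_0$, $T$ and $A_0$ by
$$T=R_0^{K_1},\qquad A_0=T^{2^{k+4}},\qquad R=A_0^{2^{k+3}}.$$
Then $R_0\geq R^{1/K}$. If $R_0<2$, the claim follows from the last bound in \eqref{ram}, so assume $R_0\geq2$. For a dual function $D$ put
$$r(a)\coloneqq\frac1X\sum_{n\leq X}D(n)\sum_{d|a,\ d>R_0}c_d(n),\qquad V(A)\coloneqq\frac1A\sum_{a\leq A}|r(a)|^2.$$
We claim that
\begin{equation}\label{VA}
V(A)\leq KR_0^{-1/K}\log^{O(1)}X\qquad(1\leq A\leq X/R).
\end{equation}

Suppose first that $A\leq A_0$. Choose phases $\epsilon_a$ with $\epsilon_ar(a)=|r(a)|$. Lemma \ref{small}, with the $1$-bounded coefficients $(d/A)\sum_{a\leq A,\,d|a}\epsilon_a$, gives $A^{-1}\sum_{a\leq A}|r(a)|\leq KR_0^{-1/K}\log X$. Also $|r(a)|\leq\tau(a)^2$ by \eqref{ram}. The Cauchy--Schwarz inequality, applied to $|r|^{1/2}\cdot|r|^{3/2}$, now gives \eqref{VA}.

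Next let $A_0<A\leq X/R$. For $a\geq1$ we have $r(a)=G(a)-G^\sharp(a)$, where
$$G(a)=\sum_{b\leq X}D(ab)\frac aX1_{1\leq a\leq X/b},\qquad G^\sharp(a)=\sum_{d\leq R_0}1_{d|a}\frac1X\sum_{n\leq X}D(n)c_d(n).$$
As functions on $\Z$, these have sizes $O(\log^2X)$ and at most $R_0^2$, by Lemma \ref{basic}. So $|G-G^\sharp|^2$ has size $O(R_0^4\log^4X)$, and Corollary \ref{dilate} gives
$$V(A)=\E_{t\sim T}\frac tA\sum_{a\leq A/t}|r(ta)|^2+O(R_0^{-1}\log^4X).$$
Since $t$ is a prime exceeding $R_0$, we have $G^\sharp(ta)=G^\sharp(a)$. For each $a\leq A$, Corollary \ref{dilate} applied to $D(a\,\cdot)$ at the scale $X/a\geq A_0$ gives $\E_{t\sim T}|G(ta)-G(a)|\leq R_0^{-5}$. As $|r|\leq1+R_0^2$, it follows that
$$V(A)=\E_{t\sim T}V(A/t)+O(R_0^{-1}\log^4X).$$
After $O(\log X)$ iterations we reach the first case. This proves \eqref{VA}.

Extend $\gamma_d$ by zero outside $(R,X/R]$. By \eqref{ram}, the function in the proposition is $\lambda*1$, where $\lambda(a)=\sum_m\gamma_{am}\mu(m)/m\ll\tau(a)\log^2X$. M\"obius inversion gives $\hat\lambda(d)=\gamma_d/d$, which vanishes for $d\leq R_0$. By \eqref{hat}, the correlation of $\lambda*1$ with $D$ is therefore $\sum_{a\leq X/R}\lambda(a)r(a)/a$. The claim follows from \eqref{VA} by dyadic decomposition and the Cauchy--Schwarz inequality.
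\end{proof}

\section{The minor arcs}

In the next lemma a dual function is sampled on a sparse set. The Cauchy--Schwarz inequality still applies, provided that we discard the diagonal terms after each step.

\begin{lemma}[Frequencies along rays]\label{minor}
Let $0<\delta\leq1/2$ and $T\geq\delta^{-K}$. Let $Z$ be a positive integer and $E\colon\Z^2\to\C$ a dual function, and suppose that
$$\E_{t\sim T}\big|\E_{z\in[Z]}E(tz,t)e(\theta z)\big|\geq\delta.$$
Then $\|q\theta\|\leq T^K/Z$ for some integer $1\leq q\leq T^K$.
\end{lemma}

\begin{proof}
We may assume $Z\geq(2T)^{2^k}$. Let $\pi_T$ be the number of primes in $(T,2T]$. For such a prime $t$ put $\psi(x,t)=\epsilon_t\,t1_{t|x}e(\theta x/t)$, and put $\psi(x,t)=0$ for all other $t$. For suitable phases $\epsilon_t$, the sum of $\psi E$ over the triangle $\{0<t\leq3T,\ 0<x\leq tZ\}$ is at least $\delta TZ\pi_T$.

Let $\mathcal B=[Z]\times[T^{1/2}]$. Translating the triangle by a sum of $k$ elements of $\mathcal B$ moves the ends of each relevant row by $O(kT^{1/2}Z)$. It therefore changes the sum by $O(kT^{1/2}Z\pi_T)$, which is negligible. The triangle has $O(T^2Z)$ points, so for some $v_0\in\Z^2$,
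\begin{equation}\label{I0}
\big|\E_{v_1,\dots,v_k\in\mathcal B}(\psi E)(v_0+v_1+\dots+v_k)\big|\gg\delta/\log T.
\end{equation}

For $0\leq j<k$, let $v_1^0,v_1^1,\dots,v_j^0,v_j^1,v_{j+1},\dots,v_k$ range independently over $\mathcal B$. For $\omega\in\{0,1\}^j$ put $(x_\omega,t_\omega)=v_0+\sum_{i\leq j}v_i^{\omega_i}+\sum_{i>j}v_i$, and define
$$\Phi_j\coloneqq1_{\text{the }t_\omega\text{ are distinct}}\prod_{\omega\in\{0,1\}^j}\cC^{|\omega|}\psi(x_\omega,t_\omega),\qquad I_j\coloneqq\sup\Big|\E\,\Phi_j\prod_{i>j}b_i\Big|.$$
The supremum is over $1$-bounded functions $b_i$ of these variables with $b_i$ independent of $v_i$. By \eqref{I0} we have $I_0\gg\delta/\log T$.

Fix everything except the first coordinate $x$ of $v_{j+1}$. Then either $\Phi_j$ vanishes identically, or the $t_\omega$ are distinct primes and $|\Phi_j|$ is $M$ times the indicator of a residue class modulo $M=\prod_\omega t_\omega\leq Z$. In both cases
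\begin{equation}\label{marginal}
\E_{x\in[Z]}|\Phi_j|\leq2.
\end{equation}

For $j\leq k-2$, apply the Cauchy--Schwarz inequality to remove $b_{j+1}$ and duplicate $v_{j+1}$. The resulting product of $\Phi_j$ and a conjugate copy equals $\Phi_{j+1}$, unless the two copies share a value of $t_\omega$. This event depends only on second coordinates and has probability $O(4^kT^{-1/2})$. By \eqref{marginal}, applied to each copy,
$$I_j^2\leq I_{j+1}+O(4^kT^{-1/2}).$$
As $T\geq\delta^{-K}$, the error term is at most $(I_0/2)^{2^k}$. Since $I_0\leq2$, induction gives $I_j\geq2(I_0/2)^{2^j}$. In particular $I_{k-1}>1/T$.

Since $b_k$ does not depend on $v_k$, we can fix everything except the first coordinate $x$ of $v_k$ so that $|\E_{x\in[Z]}\Phi_{k-1}|\geq1/T$. Increasing $x$ by $M$ multiplies $\Phi_{k-1}$ by $e(q\theta)$, where
$$q=\sum_{\omega\in\{0,1\}^{k-1}}(-1)^{|\omega|}M/t_\omega.$$
Exactly one summand is not divisible by $t_0$, so $q\neq0$. Summing the geometric series gives $\|q\theta\|\leq MT/Z$. Finally $|q|\leq2^kM$ and $M\leq(2T)^{2^k}$.
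\end{proof}

\begin{proposition}[Minor arcs for products of shifts]\label{products}
Let $F$ be as in \eqref{F-def}, let $0<\delta\leq1/2$, and suppose that $A\geq\delta^{-K}$. Let $1\leq m\leq2^k$, and let each of $F_1,\dots,F_m$ be the composition of $F$ or $\overline F$ with an affine map $\Z\to\Z$. If $Z$ is a positive integer and
$$|\E_{z\in[Z]}F_1(z)\cdots F_m(z)e(\theta z)|\geq\delta,$$
then $\|q\theta\|\leq\delta^{-K}/Z$ for some integer $1\leq q\leq\delta^{-K}$.
\end{proposition}

The bounds do not depend on the affine maps. This is what allows us to pass to sparse progressions in the next section without loss.

\begin{proof}
The function $(x,y)\mapsto D(q'x+ny)$ is dual for all integers $q',n$. Hence $F_i=M_i\alpha_i$, where $|\alpha_i|\leq1$ and
$$(M_ig)(z)\coloneqq\E_{a\in[A]}g(a)E_i(az,a)$$
for some dual function $E_i$ on $\Z^2$. Regard $M_i$ as an operator $L^2[A]\to L^2[Z]$, with uniform probability measures.

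We first remove the weights $\alpha_i$. Put $\eta=\delta/2m$. Let $\alpha_i'$ be the orthogonal projection of $\alpha_i$ to the span of the singular vectors of $M_i$ with singular value at least $\eta$, and let $F_i'=M_i\alpha_i'$. Then $|F_i'|\leq\|\alpha_i'\|_2\leq1$ and $\|F_i-F_i'\|_2\leq\eta$. Also $\alpha_i'=M_i^*g_i$ with $\|g_i\|_2\leq1/\eta$, that is,
$$\alpha_i'(a)=\E_{z\in[Z]}g_i(z)\overline{E_i(az,a)}.$$
This formula extends $\eta\alpha_i'$ to a dual function on $\Z$. Thus $E_i'(x,y)=\eta\alpha_i'(y)E_i(x,y)$ is dual, and $\eta F_i'(z)=\E_{a\in[A]}E_i'(az,a)$. By telescoping,
\begin{equation}\label{weightless}
\Big|\E_{z\in[Z]}e(\theta z)\prod_i\eta F_i'(z)\Big|\geq2\delta',\qquad\delta'\coloneqq\eta^m\delta/4\geq\delta^K.
\end{equation}

Let $T=\delta^{-K_2}$, with $K_2=C_2^k$ large, and put
$$\tilde E_i(x,y)\coloneqq\sum_{s\leq A/T}E_i'(sx,sy)\frac yA1_{T<y\leq\min(2T,A/s)}.$$
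This has size $O(\log T)$, by Lemma \ref{basic}. For $T<t\leq2T$ we have $\tilde E_i(tz,t)=(t/A)\sum_{s\leq A/t}E_i'(stz,st)$, which is $1$-bounded. We may assume $A\geq T^{2^{k+4}}$. Corollary \ref{dilate}, applied to $a\mapsto E_i'(az,a)$, then gives
$$\E_{t\sim T}|\tilde E_i(tz,t)-\eta F_i'(z)|\leq\delta'/m$$
for each $z$, if $C_2$ is large enough.

By \eqref{weightless}, the dual function $E=(C\log T)^{-m}\prod_i\tilde E_i$ satisfies the correlation hypothesis of Lemma \ref{minor} with $\delta''=\delta'(C\log T)^{-m}$. Let $K_1$ be the value of $K$ in that lemma. Since $(C\log T)^{mK_1}\leq(2CmK_1)^{mK_1}T^{1/2}$, the condition $T\geq(\delta'')^{-K_1}$ holds when $C_2$ is a large enough absolute constant. Lemma \ref{minor} now gives the claim.
\end{proof}

\section{Degree lowering with constant loss}

\subsection{Thick sets and common denominators}

A \emph{line} in $[Z]^j$ is a set obtained by fixing all coordinates but one. We measure the density of a set along lines, since its density in the whole box would cost a factor $j$ in the exponent at each stage.

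\begin{definition}[Thick sets]
A set $\cH\subset[Z]^j$ is \emph{$\eta$-thick} if it is non-empty and every line that meets it contains at least $\eta Z$ of its points. For $j=0$ the one-point set counts as thick.
\end{definition}

If $\cH$ is $\eta$-thick, then so is its projection along any coordinate, and at most $|\cH|/\eta Z$ lines in each direction meet it. By induction, $|\cH|\geq(\eta Z)^j$.

\begin{lemma}[Pruning]\label{prune}
Suppose that a non-empty finite set $\Omega$ has $j\geq1$ partitions, each into at most $|\Omega|/m$ cells. Then some non-empty $\Omega'\subset\Omega$ meets every cell in either no points or at least $m/j$ points.
\end{lemma}

\begin{proof}
While some cell has a positive number of remaining points that is less than $m/j$, delete these points. Each cell is used at most once, so fewer than $|\Omega|$ points are deleted.
\end{proof}

For a finite subset $Y$ of an abelian group, let $\cE(Y)$ be the number of solutions of $y_1+y_4=y_2+y_3$ in $Y$.

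\begin{lemma}[Splitting along a subgroup]\label{split}
If $H$ is a subgroup, then
$$\cE(Y)^{1/2}\leq\cE(Y\cap H)^{1/2}+4\cE(Y\setminus H)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $f_0,f_1$ be the Fourier transforms of the indicators of $Y\cap H$ and $Y\setminus H$, and let $a,b$ be their $L^4$ norms. No solution has exactly one entry outside $H$. By H\"older's inequality,
$$\cE(Y)=\|f_0+f_1\|_4^4\leq a^4+6a^2b^2+4ab^3+b^4\leq(a^2+4b^2)^2.\qedhere$$
\end{proof}

Given $\rho\colon\cH\to\Q/\Z$ and a set $Y\subset\cH$ on a line in direction $i$, we write $\cE_\rho(Y)$ for the energy $\cE$ of the graph $\{(h_i,\rho(h)):h\in Y\}\subset\Z\times\Q/\Z$. The denominator of $\rho(h)$ is denoted by $\ord\rho(h)$.

\begin{lemma}[Common denominator]\label{common}
Let $1\leq j\leq k$ and $0<\eta\leq1/(100k)$. Let $\cH\subset[Z]^j$ be $\eta$-thick, and let $\rho\colon\cH\to\Q/\Z$ satisfy $\ord\rho\leq R$. Suppose that $\cE_\rho(Y)\geq\eta^{17}Z^3$ for every $Y\subset\cH$ that lies on a line and has $|Y|\geq\eta^2Z$. Then there are an $\eta^{24}$-thick set $\cH'\subset\cH$ and a positive integer $Q\leq R^{2^{25j}}$ such that $Q\rho=0$ on $\cH'$.
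\end{lemma}

\begin{proof}
Put $W=\lceil\log_2(1/\eta)\rceil$ and $\kappa=2^{-25j}$. We construct a partition of $\cH$ into parts with integer weights, starting from the single part $\cH$ of weight $0$. Suppose that a part $S$ has weight less than $W$, and that for some prime power $p^l$ the set
$$S_1=\{h\in S:p^l\mid\ord\rho(h)\}$$
satisfies $0<|S_1|\leq\kappa|S|$. Then replace $S$ by $S\setminus S_1$, with the same weight, and $S_1$, with weight one greater. Continue until no such step is possible.

A final part of weight $W$ has at most $\kappa^WZ^j\leq(\eta^{25}Z)^j$ points. If a final part $S$ has smaller weight, let $Q$ be the least common multiple of the denominators on $S$. Each prime power dividing $Q$ divides $\ord\rho(h)$ for more than $\kappa|S|$ points $h\in S$, so
$$\log Q=\sum_{p^l|Q}\log p\leq\kappa^{-1}\E_{h\in S}\log\ord\rho(h)\leq\kappa^{-1}\log R.$$
An $\eta^{24}$-thick set is too large to lie in a part of weight $W$. It therefore suffices to find such a set inside any one part.

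The elements of $\Q/\Z$ whose order is not divisible by $p^l$ form a subgroup. Applying Lemma \ref{split} at every step of the construction, we find that any $Y\subset\cH$ on a line satisfies
\begin{equation}\label{tree}
\cE_\rho(Y)^{1/2}\leq4^W\sum_S\cE_\rho(Y\cap S)^{1/2}\leq4^W\sum_S|Y\cap S|^{3/2},
\end{equation}
where $S$ runs over the final parts.

For a line $\ell$ meeting $\cH$, let $Y_\ell$ be the union of those sets $S\cap\ell$ that have fewer than $\eta^{22}Z$ points. As $16^W<\eta^{-5}$, the bound \eqref{tree} gives $\cE_\rho(Y_\ell)<\eta^{17}Z^3$. Hence $|Y_\ell|<\eta^2Z\leq\eta|\cH\cap\ell|$. Removing all the sets $Y_\ell$ from $\cH$ leaves a set $\Omega$ with $|\Omega|\geq(1-j\eta)|\cH|\geq|\cH|/2$.

In each direction, the sets $S\cap\ell$ partition $\Omega$ into at most
$$\eta^{-22}\frac{|\cH|}{\eta Z}\leq\frac{2|\Omega|}{\eta^{23}Z}$$
non-empty cells. Lemma \ref{prune} gives a non-empty $\Omega'$ that meets each cell in no points or in at least $\eta^{23}Z/2j\geq\eta^{24}Z$ points. We take $\cH'=\Omega'\cap S$ for any part $S$ that meets $\Omega'$.
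\end{proof}

\subsection{Proof of the Type II inverse theorem}

Let $F$ be as in \eqref{F-def}, and let $P=n_0+q[Z]$, with $q,Z$ positive integers. Given further integers $n_\omega$ for $0\neq\omega\in\{0,1\}^j$, write
$$F_h(x)\coloneqq\prod_{\omega\in\{0,1\}^j}\cC^{|\omega|}F\big(n_\omega+q(x+\omega\cdot h)\big)\qquad(h\in[Z]^j).$$
We say that $F$ is \emph{$(j,\eta)$-biased on $P$} if, for some choice of these integers, we have $|\E_{x\in[Z]}F_h(x)|\geq\eta$ for all $h$ in an $\eta$-thick set. For $j=0$ this says that $|\E_{b\in P}F(b)|\geq\eta$.

\begin{proposition}[One step of degree lowering]\label{step}
Let $0\leq j<k$ and $0<\eta\leq1/(100k)$, and suppose that $A,|P|\geq\eta^{-K}$. If $F$ is $(j+1,\eta)$-biased on $P$, then $F$ is $(j,\eta^{28})$-biased on a progression $P'\subset P$ with $|P'|\geq\eta^K|P|$.
\end{proposition}

\begin{proof}
\emph{Step 1: frequencies.} Let $\cH\subset[Z]^j$ be the projection of the given thick set along the last coordinate, and define $F_h$ using the integers $n_{(\omega,0)}$. For each $h\in\cH$ there is a $1$-bounded function $G$, supported on $[2Z]$, such that
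$$\sum_{y\in[Z]}\Big|\sum_{x\in[Z]}F_h(x)G(x+y)\Big|^2\geq\eta^3Z^3.$$
By Plancherel's theorem there is a frequency $\theta(h)$ with
\begin{equation}\label{theta}
|\E_{x\in[Z]}F_h(x)e(\theta(h)x)|\geq(\eta^3/2)^{1/2}\geq\eta^2.
\end{equation}
Proposition \ref{products} gives $R=\eta^{-K_1}$, with $K_1=C_1^k$, and a map $\rho\colon\cH\to\Q/\Z$ such that $\ord\rho(h)\leq R$ and $\|\theta(h)-\rho(h)\|\leq R/Z$.

\emph{Step 2: a common denominator.} Suppose $j\geq1$, and let $Y\subset\cH$ lie on a line and have $|Y|\geq\eta^2Z$. Identify each point of the line with its free coordinate $y$. On the line we have $F_h(x)=G_0(x)G_1(x+y)$ for fixed $1$-bounded functions $G_0,G_1$. By \eqref{theta}, for suitable phases $\epsilon_y$,
$$\sum_{x\in[Z]}\sum_{x'\in[2Z]}G_0(x)G_1(x')1_Y(x'-x)\epsilon_{x'-x}e(\theta(x'-x)x)\geq\eta^4Z^2.$$
Two applications of the Cauchy--Schwarz inequality remove $G_0$ and $G_1$, and give
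$$\frac{\eta^{16}Z^4}4\leq\sum_{\substack{y_1,\dots,y_4\in Y\\y_1+y_4=y_2+y_3}}\Big|\sum_{x\in I}e\big((\theta(y_1)-\theta(y_2)-\theta(y_3)+\theta(y_4))x\big)\Big|,$$
where $I\subset[Z]$ is an interval depending on the $y_i$. If $\rho(y_1)+\rho(y_4)\neq\rho(y_2)+\rho(y_3)$, then the frequency here is at distance at least $R^{-4}-4R/Z\geq R^{-4}/2$ from $\Z$, so the inner sum is at most $R^4$. The right-hand side is thus at most $Z\cE_\rho(Y)+R^4Z^3$. Since $Z\geq\eta^{-K}$, we obtain $\cE_\rho(Y)\geq\eta^{17}Z^3$.

Lemma \ref{common} now provides an $\eta^{24}$-thick set $\cH'\subset\cH$ and $Q\leq R^{2^{25j}}$ with $Q\rho=0$ on $\cH'$. For $j=0$ this conclusion is trivial.

\emph{Step 3: passing to a progression.} Put $Z'=\lfloor\eta^{25}Z/QR\rfloor$, so that $Z'\geq\eta^KZ$. Partition $[Z]$ into $n$ progressions of difference $Q$ and length $Z'$, and a remainder of fewer than $QZ'\leq\eta^{25}Z$ points. By thickness, at least half of the points of $\cH'$ have no coordinate in the remainder.

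For $h\in\cH'$, the function $e(\theta(h)x)$ varies by at most $2\pi\eta^{25}$ on each progression. By \eqref{theta}, at least $\eta^3n$ of the progressions $J$ therefore satisfy $|\E_{x\in J}F_h(x)|\geq\eta^3$. Let $\Omega$ be the set of such pairs $(J,h)$ for which $h$ has no coordinate in the remainder. Then $|\Omega|\geq\eta^3n|\cH'|/2$. If $j=0$, we are done with $P'=n_0+qJ$.

Otherwise, for each $i\leq j$, partition $\Omega$ according to $J$, the line through $h$ in direction $i$, and the progression containing $h_i$. Since $nZ'\leq Z$, the number of cells is at most
$$\frac{n^2|\cH'|}{\eta^{24}Z}\leq\frac{2|\Omega|}{\eta^{27}Z'}.$$
By Lemma \ref{prune}, some non-empty $\Omega'$ meets each cell in no points or in at least $\eta^{28}Z'$ points. Choose an element $(J,h)$ of $\Omega'$. Write $J=x^*+Q[Z']$, and let $h_i^*+Q[Z']$ be the progression containing $h_i$. The set $\{h'\in[Z']^j:(J,h^*+Qh')\in\Omega'\}$ is then $\eta^{28}$-thick. Replacing $q$ by $qQ$ and $n_\omega$ by $n_\omega+q(x^*+\omega\cdot h^*)$, we see that $F$ is $(j,\eta^{28})$-biased on $P'=n_0+qJ$.
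\end{proof}

\begin{proof}[Proof of Proposition \ref{type2}]
By averaging, there is an integer $n\in(-kB,B]$ such that $\E_{x\in[B]^k}|F(n+\sum_ix_i)|^2\geq\delta/(k+1)$. The function $\overline F$ is dual. Lemma \ref{basic}(iv), with $f=F$, gives
$$\E_{x^0,x^1\in[B]^{k-1}}\Big|\E_{x\in[B]}\prod_{\omega\in\{0,1\}^{k-1}}\cC^{|\omega|}F\Big(n+x+\sum_{i<k}x_i^{\omega_i}\Big)\Big|^2\geq\Big(\frac\delta{k+1}\Big)^{2^k}\eqqcolon2k\eta.$$
Fix $x^0$ so that the same bound holds for the average over $h=x^1$, and put $q=1$ and $n_\omega=n+\sum_{i<k}(1-\omega_i)x_i^0$. Then $|\E_{x\in[B]}F_h(x)|\geq\eta$ for at least $k\eta B^{k-1}$ values of $h$. By Lemma \ref{prune}, applied to the partitions into lines, these values contain an $\eta$-thick set. So $F$ is $(k-1,\eta)$-biased on $n_0+[B]\subset[-2kB,2kB]$.

Now apply Proposition \ref{step} $k-1$ times. The bias parameter stays above $\eta^{28^k}\geq\delta^K$, and the length of the progression decreases by a total factor of at most $\delta^{-K}$. The size hypotheses therefore hold at every step if $A,B\geq\delta^{-K}$ for a larger $K$. We end with a progression $P$ such that $|P|\geq\delta^KB$ and $|\E_{b\in P}F(b)|\geq\delta^K$.
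\end{proof}

\section{Orthogonality to dual functions}\label{sec:ortho}

\begin{lemma}[Type II sums with a M\"obius factor]\label{type2-mu}
For integers $A,B\geq2$ and any dual function $D$,
$$\E_{b\in[B]}\Big|\frac1{2A}\sum_{A<a\leq2A}\mu(a)D(ab)\Big|^2\leq K\min(A,B)^{-1/K}\log(AB).$$
\end{lemma}

\begin{proof}
Let $\delta_0$ be $c/\log(AB)$ times the left-hand side, for a small absolute constant $c$. It suffices to obtain a contradiction when $\delta_0>0$ and $A,B\geq\delta_0^{-K}$. Put $B_1=2kB$. Proposition \ref{type2} gives $\delta=\delta_0^{K_1}$, with $K_1=C_1^k$, and a progression $P\subset[-B_1,B_1]$ such that
$$\Big|\sum_{A<a\leq2A}\mu(a)\sum_{b\in P}D(ab)\Big|\geq\delta AB_1.$$
Since $|P|\geq\delta B_1\geq2$, the difference $q$ of $P$ is at most $4/\delta$. Discard $b=0$, and write the positive and negative parts of $P$ as differences of initial segments. After replacing $D(n)$ by $D(-n)$ if necessary, we may take $P=\{1\leq b\leq B':b\equiv b_0\bmod q\}$, at the cost of a constant factor. Here $\delta B_1\ll B'\leq B_1$.

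Split $(A,2A]$ into $O(\delta^{-2})$ intervals of length at most $\delta^2A$. On the interval with left endpoint $a_1$, replace the condition $b\leq B'$ by $ab\leq a_1B'$. The total error is $O(\delta^2AB_1)$, which is negligible. Split further into classes modulo $q^2$. One of the resulting progressions $P'$ contributes $\gg\delta^5AB_1$.

On $P'$ the number $g=(a,q)$ is constant, and so is the class $m_0$ of $a/g$ modulo $q$. Since $P'$ contains a squarefree number, $m_0$ is coprime to $q$. Put
$$X=a_1B'/g,\qquad\lambda(m)=\mu(gm)1_{P'}(gm),\qquad D'(n)=D(gn)1_{n\equiv m_0b_0\bmod q}.$$
The contribution of $P'$ is $\sum_{n\leq X}(\lambda*1)(n)D'(n)$, and $D'$ is dual. Hence $\disc_X(\lambda*1)\gg\delta^5$.

On the other hand, $\hat\lambda(d)$ vanishes for $d>2X/B'$ and is $O(1/d)$. By Lemma \ref{major} and partial summation it is also $O(gA^{-1/10})$. So for $1\leq R\leq B'/2$, Proposition \ref{type1} and \eqref{ram} give
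$$\disc_X(\lambda*1)\ll R^2\delta^{-1}A^{-1/10}+KR^{-1/K}\log^{O(1)}X.$$
We have $\log X\ll1/\delta$. Taking $R=\delta^{-K_2}$, with $K_2=C_2^k$ large, gives the contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ortho}]
We may assume that $N$ is large. Call a function \emph{negligible} if its discrepancy at scale $N$ is at most $KN^{-1/K}$. Factors of $\log^{O(1)}N$ do not affect this property. Let $U=\lfloor N^{1/4}\rfloor$, and let the subscripts $\leq$ and $>$ denote restriction to $n\leq U$ and $n>U$. Vaughan's identities \cite[\S13.4]{ik} can be written as
\begin{align*}
\mu&=2\mu_\leq-\mu_\leq*\mu_\leq*1+\mu_>*(\mu_>*1),\\
\Lambda&=\Lambda_\leq+\log\cdot(\mu_\leq*1)-(\mu_\leq\log)*1-\mu_\leq*\Lambda_\leq*1+\mu_>*(\Lambda_>*1).
\end{align*}
The first term in each line is trivially negligible.

The last terms have the form $\mu_>*\beta$, where $\beta$ is supported on $b>U$ and $|\beta(b)|\leq\tau(b)\log b$. Absorb the cutoff $1_{[N]}$, which has size $O(\log N)$, into the dual function. Then split into dyadic ranges $A<a\leq2A$ and $B<b\leq2B$, with $A,B\geq U$ and $AB\leq N$. The Cauchy--Schwarz inequality and Lemma \ref{type2-mu} show that these terms are negligible.

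For the other terms, note that
$$\sum_{a:\,d|a}\frac{\mu(a)}{a^s}=\frac{\mu(d)}{\zeta(s)}\prod_{p|d}(p^s-1)^{-1}$$
has value $0$ and derivative $\mu(d)/\phi(d)$ at $s=1$. Estimating the tails by Lemma \ref{major}, we obtain, uniformly in $d$,
$$\sum_{a\leq U,\ d|a}\frac{\mu(a)}a\ll N^{-1/40},\qquad\sum_{a\leq U,\ d|a}\frac{\mu(a)\log a}a=-\frac{\mu(d)}{\phi(d)}+O(N^{-1/40}\log N).$$
Also $d\mid ab$ if and only if $d/(d,b)\mid a$. By \eqref{hat}, each of the functions
$$\mu_\leq*1,\qquad\mu_\leq*\mu_\leq*1,\qquad\mu_\leq*\Lambda_\leq*1,\qquad(\mu_\leq\log)*1+\Lambda^\sharp$$
is therefore of the form $\sum_{d\leq N^{1/2}}\xi_dc_d$, with $\xi_d\ll\min(\tau(d)/d,N^{-1/40})\log^{O(1)}N$. The part with $d\leq N^{1/50}$ is negligible by \eqref{ram}, and the rest is negligible by Proposition \ref{type1}. Finally, the factor $1_{[N]}\log$ has size $O(\log^2N)$, so multiplication by it preserves negligibility.
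\end{proof}

\section{The Cram\'er model}

\subsection{Completing the proof of the main theorem}

Proposition \ref{type1} allows moduli up to $N^{1-\eps}$, so a very simple sieve is enough.

\begin{lemma}[Truncated Legendre sieve]\label{sieve}
Let $w\geq2$, $0<\eps\leq1/4$ and $R=N^\eps$. Suppose that $s\coloneqq(1-2\eps)u-1\geq1$, and put $\Delta\coloneqq(C/s)^s\log^2w$, with $C$ a suitable absolute constant. There are functions $\lambda,\lambda'\ll\log w$, supported on $[N/R]$, such that
$$|\LC-\lambda*1|\leq\lambda'*1$$
and, for $d\leq R$,
$$\hat\lambda(d)=\frac{\mu(d)}{\phi(d)}1_{d|P(w)}+O(\Delta/d),\qquad\widehat{\lambda'}(d)\ll\Delta/d.$$
\end{lemma}

\begin{proof}
Put $A=N/R$ and $V=P(w)/\phi(P(w))\ll\log w$. Define
$$\lambda(a)=V\mu(a)1_{a|P(w)}1_{a\leq A},\qquad\lambda'(a)=V1_{a|P(w)}1_{A/w<a\leq A}.$$
If $(n,P(w))=1$, then $(\lambda*1)(n)=V$. Otherwise choose a prime $p<w$ dividing $n$, and pair each divisor $a$ coprime to $p$ with $ap$. All terms cancel except those with $A/p<a\leq A$. This proves the pointwise inequality.

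Without the restriction $a\leq A$, the coefficient $\hat\lambda(d)$ would equal the stated main term. Both errors are thus at most $(V/d)\sum_{a|P(w),\,a>w^s}1/a$. By Rankin's trick, and the convexity bound $s^\nu\leq1+s\nu$ for $0\leq\nu\leq1$, this sum is at most
$$s^{-s}\prod_{p<w}\Big(1+\frac{s^{\log p/\log w}}p\Big)\ll s^{-s}e^{O(s)}\log w.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $N$ exceeds an absolute constant. Since $K^{1/2^k}\ll1$, both bounds in \eqref{main-mu} follow from Lemma \ref{compare} and Theorem \ref{ortho}. So does \eqref{main-hb}, because $\Lambda-\Lambda^\sharp\ll_\eps N^\eps$ on $[N]$ by \eqref{pointwise}.

For \eqref{main-cr}, apply Lemma \ref{sieve} with $\eps=1/4$. As $u\geq\log^{1/2}N\geq\log w$, we have $\Delta\ll w^{-1}\log^2w$. Also $\disc_N(\LC-\lambda*1)\leq\widehat{\lambda'}(1)\ll\Delta$. Next,
$$\Lambda^\sharp-\lambda*1=\sum_{d\leq N^{3/4}}\frac{\gamma_d}dc_d,$$
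where $\gamma_d\ll\tau(d)\log^2N$ for all $d$, and $\gamma_d\ll\Delta$ for $d\leq w/2$. We use \eqref{ram} for $d\leq w/2$ and Proposition \ref{type1} for the other $d$. Together with Theorem \ref{ortho}, this gives
$$\disc_N(\Lambda-\LC)\leq Kw^{-1/K}\log^{C_1}N$$
for an absolute $C_1\geq1$. Now apply \eqref{upper} with $M\asymp\log N$. The ratio $\disc_N(\Lambda-\LC)/M$ is at most $1$, so it is bounded by its own $C_1$th root. This gives \eqref{main-cr}.
\end{proof}

\subsection{The asymptotic formula}

In the rest of the paper, constants may depend on $k$ and $\eps$, and we may take $\eps$ to be small.

\begin{proof}[Proof of Theorem \ref{sharp}(i)]
Let $\eps\leq2^{-k-3}$ and let $N$ be large. Apply Lemma \ref{sieve}. As $u\geq\log\log N$, we have $\Delta\log^{O_k(1)}N\ll u^{-(1-3\eps)u}$. Also $N^{-c}\ll_cw^{-k-2}$ for each fixed $c>0$. Put
$$f\coloneqq\sum_{d\leq R,\ d\nmid P(w)}\frac{\mu(d)}{\phi(d)}c_d.$$

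Both $\lambda'*1$ and $\Lambda^\sharp-\lambda*1-f$ have the form $\sum_{d\leq N/R}\gamma_dc_d/d$, where $\gamma_d\ll\tau(d)\log^2N$ for all $d$, and $\gamma_d\ll\Delta$ for $d\leq R$. The part with $d\leq R$ has $U^k[N]$ norm $O(\Delta\log^{O_k(1)}N)$, by \eqref{pointwise} and H\"older's inequality. The part with $d>R$ has norm $O(N^{-c})$, by Proposition \ref{type1}, \eqref{pointwise} and \eqref{upper}. A pointwise inequality $|g_1|\leq g_2$ implies $\|g_1\|_{U^k[N]}\leq\|g_2\|_{U^k[N]}$, so the bound for $\lambda'*1$ passes to $\LC-\lambda*1$. With \eqref{main-hb} we conclude that
\begin{equation}\label{reduced}
\|\Lambda-\LC\|_{U^k[N]}=\|f\|_{U^k[N]}+O\big(N^{-c}+u^{-(1-3\eps)u}\big).
\end{equation}

It remains to evaluate the norm of $f$. Let $g_p=-c_p/(p-1)$. This function equals $-1$ on multiples of $p$ and $1/(p-1)$ elsewhere, so $g_p$ has mean $0$ and $|g_p|$ has mean $2/p$. For $S\subset\{0,1\}^k$ put
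$$\Gamma_p(S)\coloneqq\E_{(x,h)\in(\Z/p\Z)^{k+1}}\prod_{\omega\in S}g_p(x+\omega\cdot h).$$
Then $\Gamma_p(\emptyset)=1$, and $\Gamma_p(S)=0$ when $|S|\in\{1,2\}$. If $|S|\geq3$, the affine span of $S$ has dimension $r(S)\geq2$. For large $p$, some $r(S)+1$ of the forms are independent modulo $p$, and hence
\begin{equation}\label{local}
\Gamma_p(S)\ll p^{-r(S)-1}.
\end{equation}
In particular $\beta_p=\sum_S\Gamma_p(S)=1+O(p^{-3})$. The point $(x,h)=(1,0)$ shows that $\beta_p>0$.

For the full cube, the point $(x,h)=0$ contributes $p^{-k-1}$. At any other point some factor equals $1/(p-1)$, and the remaining vertices still span $k$ dimensions. Hence
\begin{equation}\label{fullcube}
\Gamma_p(\{0,1\}^k)=p^{-k-1}+O(p^{-k-2}).
\end{equation}

Expand $\|f\|_{U^k[N]}^{2^k}$ as a sum over squarefree tuples $(d_\omega)$, and put $S_p=\{\omega:p\mid d_\omega\}$. Each term is the average, over a convex body, of a $1$-bounded function of period at most $R^{2^k}$. It therefore equals $\prod_p\Gamma_p(S_p)+O(R^{2^k}/N)$. By \eqref{local} and Rankin's trick, we may drop the conditions $d_\omega\leq R$ with an error $O(1/R)$. The conditions $d_\omega\nmid P(w)$ say that the sets $S_p$ with $p\geq w$ cover the cube. Thus
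$$\|f\|_{U^k[N]}^{2^k}=\Big(\prod_{p<w}\beta_p\Big)\sum_{\substack{(S_p)_{p\geq w}\\\bigcup_pS_p=\{0,1\}^k}}\ \prod_{p\geq w}\Gamma_p(S_p)+O(1/R),$$
where all but finitely many $S_p$ are empty.

The terms with one non-empty $S_p$ are given by \eqref{fullcube}. Consider a non-zero term with at least two. We have $|S|\leq2^{r(S)}$, since $S$ projects injectively to some $r(S)$ coordinates. As each $r(S_p)\geq2$, we get
$$2^k\leq\sum_p2^{r(S_p)}<2^{\sum_pr(S_p)},$$
with sums over the non-empty $S_p$. So $\sum_pr(S_p)\geq k+1$. By \eqref{local}, these terms contribute at most
$$w^{-k-1}\Big(\prod_{p\geq w}\Big(1+\sum_{|S|\geq3}|\Gamma_p(S)|w^{r(S)}\Big)-1\Big)\ll w^{-k-1}\sum_{p\geq w}\frac{w^2}{p^3}\ll\frac{w^{-k-1}}{\log w}.$$
Since $\sum_{p\geq w}p^{-k-1}\asymp w^{-k}/\log w$, we have shown that
$$\|f\|_{U^k[N]}^{2^k}=(1+O(1/w))\,\mathfrak S_k\sum_{p\geq w}p^{-k-1}.$$
Insert this in \eqref{reduced} and replace $\eps$ by $\eps/3$.
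\end{proof}

\subsection{Sharpness of the range}

The lower bound reflects the known oscillation of the sifting function; see Hildebrand and Maier \cite{hm}. We give a short proof of what we need, by the method of Granville and Soundararajan \cite{gs}.

\begin{proof}[Proof of Theorem \ref{sharp}(ii)]
Here $o(1)$ refers to $w\to\infty$, so that $\log w=e^{o(v)}$. Define $\xi\sim\log v$ by $e^\xi/\xi=v$. For complex $z=\xi+O(1)$, the prime number theorem and partial summation give
\begin{equation}\label{pnt}
\sum_{p<w}p^{-1+z/\log w}=\int_{1/2}^1\frac{e^{z\nu}}\nu\,d\nu+o(v)=(e^{z-\xi}+o(1))v,
\end{equation}
the primes $p\leq w^{1/2}$ contributing $O(\log\log w+\xi e^{\xi/2})$.

Let $V=P(w)/\phi(P(w))$ and
$$M(x)\coloneqq\sum_{n\leq x}(\LC(n)-1)=\{x\}-V\sum_{a|P(w)}\mu(a)\{x/a\}.$$
Since $\{y\}\leq y^\sigma$ for $0\leq\sigma\leq1$, we have $|M(x)|\leq2Vx^\sigma\prod_{p<w}(1+p^{-\sigma})$. Put $\Psi(\nu)=|M(w^\nu)|w^{-\nu}e^{\xi\nu}$ for $\nu\geq0$. Taking $\sigma=1-(\xi\pm\eps)/\log w$ and using \eqref{pnt}, we find that
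$$\Psi(\nu)\leq\exp\big(\mp\eps\nu+(e^{\pm\eps}+o(1))v\big).$$
Hence the integral of $\Psi$ over $|\nu-v|>\eps v$ is at most $\exp((1-\eps^2/3)v)$.

As $M$ is bounded, for $\operatorname{Re}s>0$ we have
$$s\int_1^\infty M(x)x^{-s-1}\,dx=\zeta(s)\Big(V\prod_{p<w}(1-p^{-s})-1\Big).$$
Take $s=1-(\xi+i\pi)/\log w$. Then $|\zeta(s)|\gg1$, so by \eqref{pnt} the right-hand side has modulus at least $e^{(1-o(1))v}$. The left-hand side is $O(\log w\int_0^\infty\Psi)$. It follows that $\Psi(u)\geq1$ for some $u$ with $|u-v|\leq\eps v$.

For $N=w^u$ we now have $|M(N)|\geq Ne^{-\xi u}=Nu^{-(1+o(1))u}$. This is much larger than $N^{9/10}$. The claim follows from Lemma \ref{major} and \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{range}]
The prime number theorem gives $\sum_{p\geq w}p^{-k-1}\sim1/(kw^k\log w)$. If $\log w\leq(1-\eps)L$, then $\log u\geq(\frac12-o(1))\log\log N$, and so
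$$u\log u\geq\big((1-\eps)^{-2}-o(1)\big)k2^{-k}\log w.$$
The last error term in Theorem \ref{sharp}(i) is then of smaller order than the main term.

For the second claim, choose $v$ with $v\log v=(1-\eps)k2^{-k}\log w$, and apply Theorem \ref{sharp}(ii) with a much smaller $\eps'$ in place of $\eps$. The resulting $N$ satisfies $\log w=((1-\eps)^{-1/2}+O(\eps'))L\leq(1+\eps)L$. For this $N$ the norm is at least $w^{-(1-\eps/2)k/2^k}$, which is incompatible with the asymptotic formula.
\end{proof}

\end{document}
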